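# Radial stability of the Guderley converging shock for every adiabatic exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma>1$, in both cylindrical and spherical symmetry, we construct an analytic self-similar converging shock for the compressible Euler equations and prove that it is nonlinearly stable under radial perturbations. The gas ahead of the shock may be non-uniform and moving. Stability was previously known for spherical shocks with $\gamma\le5/3$ and a constant state ahead, by a computer-assisted proof. Our proof uses no computer assistance.

## 1. Introduction

Let $d\in\{2,3\}$, $m=d-1$ and $\gamma>1$. The radial Euler equations are
$$\rho_t+(\rho u)_r+\frac{m\rho u}r=0,\qquad u_t+uu_r+\frac{p_r}\rho=0,\qquad p_t+up_r+\gamma p\Big(u_r+\frac{mu}r\Big)=0, \tag{1}$$
with the Rankine–Hugoniot and Lax conditions at shocks. Put $c^2=\gamma p/\rho$.

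A *Guderley solution* [3] with exponent $\lambda>1$ has a shock at $r=(-t)^{1/\lambda}$. Inside the shock, $(\rho,u,p)=(1,0,0)$. Outside it, the vector
$$\mathbf w:=\big(\ln\rho,\ r^{\lambda-1}u,\ \ln(r^{\lambda-1}c)\big)$$
equals $\bar{\mathbf w}(\zeta)$, where $\zeta=-t/r^\lambda$ and $\bar{\mathbf w}$ is analytic on $[0,1]$.

**Previous results.** Jang, Liu and Schrecker [2] proved that Guderley solutions exist for $1<\gamma\le3$, with uniqueness for $\gamma\le5/3$. For $\gamma>3$ they were, to my knowledge, known only numerically [4].

Radial stability was suggested by the mode computations of Morawetz [5]. Cialdea [1] proved it for $d=3$ and $1<\gamma\le5/3$, with a constant state $(1,0,p_0)$ ahead of the shock, using interval arithmetic on a computer. This is the best stability result I know of. The paper [1] anticipates extensions to other parameters and to non-constant interior states, but does not prove them. For stability and instability of shock-free implosions, see [6, 7].

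**Theorem 1.** For $d\in\{2,3\}$ and every $\gamma>1$ there is a Guderley solution $(\bar\rho,\bar u,\bar c)$. For $\gamma\le5/3$ it is the solution of [1, 2].

**Theorem 2.** For the solution of Theorem 1 there are $\varepsilon_0,\nu,C_0>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$.

Let $(\rho^a,u^a,p^a)$ be a $C^1$ solution of (1) on $|t|\le1$, $0\le r\le2$, with $u^a(t,0)=0$, $p^a\ge0$ and
$$\|(\rho^a-1,u^a,p^a)\|_{C^1}\le\varepsilon .$$
At $t=-1$ prescribe this flow for $r<1$. For $r\ge1$ prescribe $C^1$ data with
$$\sum_{l=0,1}\big|(r\partial_r)^l\big(\mathbf w(-1,r)-\bar{\mathbf w}(r^{-\lambda})\big)\big|\le\varepsilon .$$
Assume that the Rankine–Hugoniot conditions and their first-order compatibility conditions hold at $r=1$.

Then there are $t_*,\kappa_*,\rho_*$ with $|t_*|+|\kappa_*-1|+|\rho_*-1|\le C_0\varepsilon$, and a unique piecewise $C^1$ solution on $[-1,t_*)$ with a single Lax shock $r=s(t)$, equal to $(\rho^a,u^a,p^a)$ inside the shock. It satisfies
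$$\Big|\frac{s(t)^\lambda}{\kappa_*(t_*-t)}-1\Big|\le C_0\varepsilon s(t)^\nu,\qquad 
\sum_{l=0,1}|(r\partial_r)^l(\mathbf w-\mathbf w_*)|\le C_0\varepsilon\min(1,r)^\nu\quad(r\ge s(t)). \tag{2}$$
Here $\mathbf w_*$ corresponds to the exterior flow $(\rho_*\bar\rho,\kappa_*\bar u,\kappa_*\bar c)(\kappa_*(t-t_*),r)$, continued analytically slightly past its shock.

In particular, $\|u\|_\infty$ and $\|c\|_\infty$ are comparable to $(t_*-t)^{1/\lambda-1}$, the density stays bounded, and no other singularity forms before $t_*$. By [10], all radial data sufficiently $H^4$-close to $(1,0,p_0)$, with $p_0>0$ small, generate admissible interior flows.

**What is new.**

- Existence for $\gamma>3$.
- Stability for $d=3$ with $\gamma>5/3$, and for $d=2$ with every $\gamma>1$.
- Non-constant, time-dependent flows ahead of the shock.
- A proof that can be checked by hand, including in the range covered by [1].

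I do not claim uniqueness of $\lambda$ for $\gamma>5/3$. Theorem 2 holds for every profile produced by the construction in §3.

**Method.** Weighted maximum estimates for differentiated Riemann variables, split at the sonic line, are taken from [1, 6]. Such variables go back to Lax and John [9], and the barrier behind Lemma 4(a) is of the type used in [2]. The new ingredient is to use as coordinate the ratio of the density to the mean enclosed density. No modulation is then needed, the equations become polynomial, and their couplings are weak enough for crude bounds to suffice.

All decimals below are bounds, rounded in the safe direction.

## 2. Scale-invariant variables

Put $\alpha=(\gamma-1)/2$, $q=2/\gamma$ and $D=d/m\in\{3/2,2\}$. Where $u<0$, define
$$U=\ln|u|,\quad P=\frac{\ln p}\gamma,\quad S=P-\ln\rho,\quad M=\frac{|u|}c,\quad \omega=\frac{\rho r^d}{d\int_0^r\rho\,\tilde r^m\,\mathrm d\tilde r},\quad k=\omega-1 .$$
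Just behind a shock entering a uniform cold gas at rest, these take the values
$$k_0=1/\alpha,\qquad\omega_0=1+k_0,\qquad M_0=k_0n_0,\qquad\text{where } n_0=(2+k_0)^{-1/2}.$$
Note that $q=2n_0M_0=2-4n_0^2$, $M_0^2=qk_0/2$ and $\alpha q=1-q/2$. Our coordinate is $\xi=\ln(\omega_0/\omega)$.

Let
$$X=\frac r{m|u|}(\partial_t+u\partial_r),\qquad N=\frac rm\partial_r,\qquad E_\pm=N\pm MX .$$
The fields $-E_-$, $X$, $E_+$ are future-directed, with speeds $u-c$, $u$, $u+c$. Set
$$a=M\,XU,\quad b=XP,\quad j=b+a,\quad i=b-a,\quad e=-\tfrac12NS,\quad\sigma=e/\omega,$$
$$h=D-b,\qquad n=\alpha M,\qquad G=(1+M)j-M,\qquad H=(1-M)i+M,$$
$$T=1-(1-n)j-e,\qquad T_*=1-(1+n)i-e.$$

**Lemma 3.** Solutions of (1) satisfy
$$E_-j=Gh-aT,\qquad E_+i=Hh+aT_*,\qquad XM=a-nb,\qquad X\sigma=0, \tag{3}$$
$$E_-\xi=D(k-M)+Mi-2e,\qquad E_+\xi=D(k+M)-Mj-2e,\qquad X\xi=h. \tag{4}$$

*Proof.* Equations (1) read $NU=b-1$, $NP=Ma$, $XS=0$. The enclosed mass is constant along $X$. This gives $X\xi=h$ and $N\xi=Dk-Ma-2e$, hence (4).

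Since $\ln M=U-\alpha P-S/2+\text{const}$, we have $XM=a-nb$, $E_+\ln M=-T$ and $E_-\ln M=-T_*$.

Next, $[N,X]=h(X+N)$. Applying this to $P$, $U$ and $S$ gives
$$Nb-X(Ma)=h(b+Ma),\qquad N(a/M)-Xb=h(a/M+b-1),\qquad Xe=-he.$$
The first identity plus or minus $M$ times the second gives $E_-j=Gh+aE_+\ln M$ and $E_+i=Hh-aE_-\ln M$. The third gives $X\sigma=0$. As usual, for $C^1$ solutions these equations hold along the respective characteristics [8]. ∎

**Self-similar solutions.** Write $(u,c)=-\frac r{\lambda t}(V,C)$. The classical profile equations [2, 4] are $r\partial_r(V,C)=(\mathcal G,\mathcal F)/\mathcal D$, where
$$\mathcal D=(1+V)^2-C^2,\qquad\mathcal G=C^2\big(dV+q(\lambda-1)\big)-V(1+V)(\lambda+V),$$
$$\frac{\mathcal F}C=C^2\Big(1+\frac{\lambda-1}{\gamma(1+V)}\Big)-a_1(1+V)^2+a_2(1+V)-\alpha(\lambda-1),$$
with $a_1=1+m\alpha$ and $a_2=m\alpha+(\lambda-1)(\alpha-1)$.

Homogeneity of the enclosed mass gives $1+V=1/\omega$, so $C=k/(\omega M)$. Hence
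$$Y:=(N-kX)/\omega=(r\partial_r+\lambda t\partial_t)/m .$$
Put
$$\beta=\frac{\lambda-1}m,\qquad B=\beta\omega,\qquad y=\frac kM,\qquad\chi=\frac{y-1}{y+1},\qquad A=\frac ah .$$
The relations $YU=-\beta$ and $YP=YS=-q\beta$ become
$$b-ya=1-B,\qquad kb-Ma=qB,\qquad e=qB/2. \tag{5}$$
The first two are equivalent to
$$(k-M)j=B(q+M)-M,\qquad(k+M)i=B(q-M)+M. \tag{6}$$

We parametrize the exponent by $\mu>0$, which will be the Mach number at the sonic point $k=M$:
$$\beta=\frac\mu{(1+\mu)(q+\mu)}\le(1+\sqrt q)^{-2}. \tag{7}$$
Then $\beta(1+x)(q+x)-x=\beta(x-\mu)(x-q/\mu)$ for all $x$. By algebra alone, (5) gives
$$(k^2-M^2)a=M\beta(k-\mu)(k-q/\mu),\qquad(k+M)H=\omega\big[M+\beta(1-M)(q-M)\big], \tag{8}$$
$$G=\Gamma\vartheta,\qquad\text{where }\Gamma:=\beta(M-q/\mu),\quad\vartheta:=\frac{\omega(M-\mu)}{k-M},$$
as well as $T=-(1+y)(a-nb)$ and $T_*=\chi T$.

A prime denotes $\mathrm d/\mathrm d\xi=-\omega\,\mathrm d/\mathrm dk$. The profile equations and their shock data become
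$$M'=\Phi:=\frac{a-nb}h=-\frac T{(1+y)h},\qquad M(k_0)=M_0,\qquad r\partial_r\xi=mkh. \tag{9}$$

## 3. Proof of Theorem 1

Define $\mu_-\in(0,k_0)$ by $\mu_-(1+\mu_-)=q\omega_0/2$. Let $\mathcal C$ be the set of positive Lipschitz functions $M(k)$ on $[\mu_-,k_0]$ with $M(k_0)=M_0$ that satisfy the following constraint almost everywhere.

| Case | Range | Constraint |
|---|---|---|
| 1 | $k_0\le2$, that is $\gamma\ge2$ | $-M/2k\le M'\le0$ |
| 2 | $2<k_0<14$ | $-M/2k\le M'\le2/3$ |
| 3 | $k_0\ge14$, that is $\gamma\le8/7$ | $0\le M'\le2/3$ |

This set is nonempty, convex, and compact in the uniform norm. For $M\in\mathcal C$, the function $\omega M^2/k$ is nonincreasing in $k$, and $M/k$ is strictly decreasing. So there is a unique $\mu\in[\mu_-,k_0)$ with $M(\mu)=\mu$.

For $\mu<k\le k_0$, define $\beta$ by (7) and $a,b,e$ by (5). Put
$$\xi_s=\ln\frac{\omega_0}{1+\mu},\qquad\Delta=\xi_s-\xi,\qquad\Xi=\tfrac12\ln\omega_0 .$$

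**Lemma 4.** For $M\in\mathcal C$ and $\mu<k\le k_0$ the following hold.

(a) We have $q\omega_0/2\le\omega M^2/k\le\mu(1+\mu)$ and $y\le1/n_0$. Moreover
$$M\ge qy/2,\qquad M(1+M)\ge q\omega_0/2,\qquad\xi\le\Xi\le\ln(1+M).$$
In Cases 2 and 3, $M\ge0.82q$. These bounds also hold at $k=M=\mu$.

(b) We have $y|a|\le B|k-q/\mu|/(\omega+\mu)$ and $\vartheta\le(1+M)/(1+2M)$. If $M'\le\bar s$ with $\bar s\ge0$, then $-\vartheta\le\bar s\Delta/(1-\exp(-\Delta))$.

(c) We have $0\le b\le3/5$, $h\ge0.9$, $j\le1$ and $A\le2/3$. In Case 1, also $G\le0$, $i\le q/(q+M)$ and $b\le1/2$.

(d) The function $\Phi$ satisfies the constraint imposed on $M'$.

*Proof.* (a) The first two claims follow from the monotonicity just noted. They imply the next two. Since $q\omega_0/2\ge\omega_0-\sqrt{\omega_0}$, we get $\omega\ge1+M\ge\sqrt{\omega_0}$, which bounds $\xi$. If $q\ge1$, then $\omega_0=(2+q)/(2-q)\ge3q$. Hence $M(q+M)\ge3q^2/2$, so $M\ge0.82q$.

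(b) The upper bound on $\omega M^2/k$ gives
$$k^2-M^2\ge k(k-\mu)(\omega+\mu)/\omega,\qquad M-\mu\le(k-\mu)/2\omega .$$
With (8), these prove the first two claims. If $M<\mu$, use $\mu-M\le\bar s\Delta$ and $k-M\ge k-\mu=\omega(1-\exp(-\Delta))$.

(c) We have $B\ge\mu/(q+\mu)\ge1/3$ and $M^2\le k\mu$. Therefore
$$(k^2-M^2)b=qBk-(1-B)M^2\ge0 .$$
By (6), $j\le1$ is equivalent to $\frac{q+M}{q+\mu}\le\frac{k(1+\mu)}{\omega\mu}$. This holds because the right side is at least $\max(1,M^2/\mu^2)$.

In Case 1, $\mu\le M\le M_0\le q\le1$, so $\Gamma\le0\le\vartheta$. Thus $G\le0$, $j\le M/(1+M)$ and $\beta(1+M)\le M/(q+M)$. Using $\omega/(k+M)\le(1+M)/2M$ in (6) gives $i\le q/(q+M)$. Hence $b\le1/2$.

In Cases 2 and 3, if $a\le0$ then $b\le1-B\le q/(q+\mu)<3/5$. If $a\ge0$, then (5) and (b) give
$$b\le1-B\,\frac{1+\mu+q/\mu}{\omega+\mu}\le\frac{\mu(\mu+2q)}{(q+\mu)(1+2\mu)}\le\frac35 .$$
The last step is $\mu^2+3\mu+3q\ge4q\mu$. It holds when $1\le q\le7/4$, and also when $q\le2$ and $\mu\ge3$.

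Finally, $A\le(1-b)/(\frac32-b)\le2/3$.

(d) First, $\Phi\le A\le2/3$. Next, (5) gives $h(1+2y\Phi)=D-2+2B-(2\alpha k-1)b$. So $\Phi\ge-M/2k$ follows from
$$(2\alpha k-1)b\le2B-\tfrac12. \tag{10}$$
To prove (10), we may assume $\frac12\le\alpha k\le1$.

Suppose $a\ge0$. In Case 1, $B\ge1-b\ge\frac12$, which suffices. Otherwise $\alpha q\le\frac12$, and $a\ge0$ means $B\ge k/(k+q)$. So $B\ge\alpha k/(\alpha k+\frac12)$. This bound is concave in $\alpha k$, and with $b\le3/5$ it gives (10) at both endpoints.

Suppose $a\le0$. Then $kb\le qB+\frac q2ya$, that is, $(\gamma k-1)b\le3B-1$. Also $\gamma k-1\ge\omega_0(2\alpha k-1)$. It therefore suffices that $3B-1\le\omega_0(2B-\frac12)$. This is clear if $\omega_0\ge3/2$. If $\omega_0<3/2$, then $\mu\le q$, so $\frac13\le B\le\omega_0/2$, and the inequality holds at both endpoints.

In Case 1, $j\le\frac12$, and $e\le\frac38$ by (7). So $T>0$ and $\Phi<0$.

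In Case 3, $3.5\le M_0\le M\le\mu$ and $\omega_0\le M_0(1+M_0)$. Hence $\xi_s\le\ln M_0$, $M\le1.24M_0$ and $n\le0.31$. Since $0\le\Gamma\le\beta M\le1$, part (b) gives
$$0\le-G\le\tfrac23\min(1+\Delta,B)\le0.77e. \tag{11}$$
As $e\ge q\mu/(2q+2\mu)\ge7/12$, we conclude that
$$T=n+(1-n)\frac{1-G}{1+M}-e\le0.464-0.828e<0.\qquad∎$$

**From the shock to the sonic point.** Given $M\in\mathcal C$, extend $\Phi$ by zero to $k\le\mu$. Solve
$$\hat M'=\max(\Phi,-\hat M/2k),\qquad\hat M(k_0)=M_0 .$$
The map $M\mapsto\hat M$ sends $\mathcal C$ into itself, and it is continuous by dominated convergence. Schauder's theorem gives a fixed point. By Lemma 4(d), the fixed point solves (9) on $(\mu,k_0]$.

**Analyticity at the sonic point.** Let $\theta=(M-\mu)/(k-\mu)\in[-\frac23,\frac1{2\omega}]$. Since $G=\omega\Gamma\theta/(1-\theta)$, equation (9) takes the form
$$(k-\mu)\frac{\mathrm d\theta}{\mathrm dk}=F(k,\theta)-\theta,\qquad F=-\Phi/\omega .$$
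The function $F$ is analytic near the closure of our curve, because $h\ge0.9$.

Every limit point of $\theta$ as $k\downarrow\mu$ is a zero of $F(\mu,\theta)-\theta$. Indeed, any other value is eventually crossed in only one direction, and it cannot be the limit because $1/(k-\mu)$ is not integrable. At a limit point,
$$|\partial_\theta F|=\frac{|1-n-\omega\theta|\,|\Gamma|}{2h\omega(1-\theta)^2}\le\frac{|\Gamma|}{1.8(1-\theta)}\le\frac34,$$
since there $-\frac23\le\Gamma=\frac\mu{1+\mu}-\frac q{q+\mu}\le1-\theta$. These zeros are therefore isolated, and $\theta$ converges to some $\theta_*$.

The Briot–Bouquet theorem [11] states that an analytic equation $x\theta_x=f(x,\theta)$ with $f(0,\theta_*)=0$ has an analytic solution through $(0,\theta_*)$, provided $f_\theta(0,\theta_*)$ is not a positive integer. Here $f_\theta<0$. The modulus of the difference between that solution and ours is thus nondecreasing as $k\downarrow\mu$, and it tends to zero. So the two coincide, and $M$ extends analytically through $k=\mu$.

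**Beyond the sonic point.** At the sonic point $(V_s,C_s)$ we have $V'>0>C'$. So the trajectory enters the region $\{V>V_s,\ 0<C<C_s\}$, where $\mathcal D>0$.

In this region $\mathcal F/C$ increases in $C$. It decreases in $V$, because $(1+\mu)a_2\le2m\alpha+m\le2a_1$. It vanishes at the sonic point, so it is negative in the region.

On the side $V=V_s$, the function $\mathcal G$ is affine in $C^2$, positive at $C=0$ and zero at $C_s$. Hence it is positive there. For large $V$ it is negative.

The trajectory therefore stays in a compact subset of $\{\mathcal D>0\}$, and $C\downarrow0$. The limiting equation $r\partial_rV=-V(\lambda+V)/(1+V)$ then forces $V\to0$.

The linearization at the origin is $-\lambda\,\mathrm{Id}$. Hence $(V,C)/\zeta$ is bounded and solves a regular analytic ODE in $\zeta$ up to $\zeta=0$, with $C/\zeta>0$. The mass equation $(1+V)r\partial_r\ln\rho=-dV-r\partial_rV$ shows that $\ln\rho$ is analytic as well.

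If $\gamma\le5/3$, then $\mu(1+\mu)\ge2q$, so $\mu^2>q$. The sonic point is then the point $P_6$ of [2], crossed with $\mathrm dC/\mathrm dV<0$. There is only one such analytic connection from the shock, by [2, Theorem 2.9 and Lemma 5.4]. ∎

## 4. Weights for the linearized system

For any flow put $\tilde j=j-\bar j(\xi)$, where the bar denotes the profile. Define $\tilde i,\tilde M,\tilde\sigma$ likewise. In this section all coefficients are evaluated on the profile, and bars are dropped.

By (3) and (4), up to terms quadratic in $(\tilde j,\tilde i,\tilde M,\tilde\sigma)$,
$$\begin{aligned}
E_-\tilde j&=R_j\tilde j+(R_i-Mj')\tilde i+(a+2j')\omega\tilde\sigma+\big(R_M+(D-i)j'\big)\tilde M,\\
E_+\tilde i&=Q_i\tilde i+Q_j\tilde j+(2i'-a)\omega\tilde\sigma+Q_M\tilde M,\\
X\tilde M&=\tfrac12x\tilde j-\tfrac12(2-x)\tilde i-\alpha b\tilde M,\qquad X\tilde\sigma=0.
\end{aligned} \tag{12}$$
Here $x=1-n+M'$, $i'=(H+\chi AT)/(k+M)$, and
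$$R_j=(1+M)h-\tfrac12(G+T)+(1-n)a,\qquad R_i=\tfrac12(T-G),\qquad R_M=-(1-j)h-\alpha aj,$$
$$Q_i=(1-M)h-\tfrac12(H+\chi T)-(1+n)a,\qquad Q_j=\tfrac12\chi\big[T(1+(1-\chi)A)-H\big],$$
$$Q_M=(1-i)h-\alpha ai-(h-a)i'.$$

Varying $\beta$ in (5) and (6) at $(k_0,M_0)$ gives the shock relations $\tilde i=\varrho\tilde j$ and $\tilde\sigma=\eta\tilde j$, where
$$\varrho=\frac{(1-n_0)(2n_0-1)}{(1+n_0)(2n_0+1)},\qquad\eta=\frac{n_0(1-2n_0^2)}{(1+n_0)(1+2n_0)}\le\min\Big(0.086q,\ 0.12,\ \frac1{M_0+3}\Big).$$

**Proposition 5.** There are polynomials $W,I,K$ in $\xi$ with $W(0)=1$ and $I(0)\ge|\varrho|$ such that, on $[0,\xi_s]$, we have $W>0$, $I>0$, $K\ge0$ and
$$R_jW-(k-M)hW'>|R_i-Mj'|I+|a+2j'|\omega\eta+|R_M+(D-i)j'|K, \tag{W1}$$
$$(k+M)hI'>Q_iI+|Q_j|W+|2i'-a|\omega\eta+|Q_M|K, \tag{W2}$$
$$2hK'\ge|x|W+(2-x)I. \tag{W3}$$

The proof occupies the rest of this section. To bound $j'$, differentiate the profile equation $(k-M)hj'=Gh-aT$:
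$$(k-M)hj''=\mathcal Aj'+\mathcal S,$$
$$\mathcal A=R_j+h(\omega+M')+\tfrac12(k-M)(i'+j'),\qquad\mathcal S=R_ii'+R_MM'-ae .$$

**Comparison principle.** Let $v>0$. If $\mathcal Av>|\mathcal S|$ at $\xi_s$ and wherever $|j'|=v$, then $|j'|<v$ on $[0,\xi_s]$.

Indeed, the conclusion holds at $\xi_s$, where $k=M$. At the last point with $|j'|=v$, the function $|j'|$ would be strictly increasing, which is impossible. The same principle applies to $Mj'$, with coefficient $\mathcal A+(y-1)hM'$ and source $M\mathcal S$.

### Case 1: $k_0\le2$

Put $\ell=M/q\ge y/2$ and $g=-G$. Then $n=\ell-M/2$ and $j=(M-g)/(1+M)$. Lemma 4, its proof, and (6) give
$$M\le1,\quad y\le2,\quad h\ge1,\quad0.41\le n\le0.708,\quad\tfrac13\le i\le\tfrac1{1+\ell}\le\tfrac23,\quad i\le H\le\tfrac{2+M}3,$$
$$0\le g\le\beta q/\mu\le\tfrac23,\qquad j\ge-i,\qquad\tfrac M6\le e\le\tfrac38,\qquad0<T\le h .$$
The lower bound on $n$ comes from $n(1+k_0n)\ge\frac{1+k_0}{2+k_0}$. The bound $T\le h$ comes from $M'\ge-1/2y$.

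Since $a=b-i=(j-i)/2$, we have
$$-i\le a\le\tfrac1{12},\qquad(1+M)|a|\le\tfrac23,\qquad A\ge-\tfrac23i .$$
Thus $|AT|\le H$, and so $0\le2Mi'\le H$.

Expanding $R_j$ gives
$$2R_j=(2D-3)(1+M)+2+4M+e-2j(M+n)-i(2-\ell+\tfrac32M).$$
Because $\frac12\le\frac{M+n}{1+M}\le\frac{1+n_0}{1+2n_0}\le\frac34$, it follows that
$$R_j\ge(D-\tfrac32)(1+M)+\tfrac12+\tfrac56M+\tfrac12g+\varsigma, \tag{13}$$
where
$$\varsigma:=\tfrac12[1-i(2-\ell)]\ge\max\big\{\tfrac34(\tfrac23-i),\ \tfrac14(y-1)\big\}.$$
Since $1-n\le(1+M)/2$, we also have $0<R_i\le\frac12+\frac34g$.

If $j\le0$, then $n|a|\le ni\le\frac12$, $ni^2\le\frac14$, $|j|\le g$ and $M|j|\le g^2/4$. If $j\ge0$, then $n|a|\le\frac14$ and $j\le\min(M,\frac12)$. In both cases
$$n|aj|\le h/6,\qquad\tfrac32M(1-j)+n|aj|\le\tfrac32M+\tfrac34g+0.011. \tag{14}$$

*Bound on $j'$.* Using $|M'|\le\frac12$ and $1-j\le5/(3+3M)$,
$$\begin{aligned}M|\mathcal S|&\le(\tfrac12+\tfrac34g)\tfrac{2+M}6+h\Big(\tfrac{5M}{6(1+M)}+\tfrac1{12}\Big)+\tfrac M{4(1+M)}\\
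&\le(\tfrac15+\tfrac g5+\tfrac M6)+h(\tfrac25M+0.163)+(\tfrac M6+0.01)\\
&<\tfrac25\big[\tfrac12+\tfrac56M+\tfrac12g+h(\tfrac12+M)\big].\end{aligned}$$
At $\xi_s$, and wherever $|Mj'|=\frac25$, the last bracket is at most $\mathcal A+(y-1)hM'$, by (13). Hence $|Mj'|<\frac25$.

*Weights.* Put $\tau=\xi/\Xi\le1$ and take
$$W=1,\qquad I=0.03+0.13\tau+0.09\tau^3,\qquad K=\int_0^\xi(0.295+0.705I)\,\mathrm d\xi .$$
Then $I\le0.25$ and $K\le0.38\xi\le0.38\tau M$. Also $|\varrho|\le(3-2\sqrt2)^2<0.03$. Inequality (W3) holds because $-0.21\le x\le0.59$.

*Proof of (W1).* Since $q\le2M/y$, we have $\eta\omega/M\le0.172(1/y+M)$. The right side of (W1) is therefore at most
$$0.25(0.9+\tfrac34g)+0.172(1+M)(M|a|+0.8)+0.38\big[DM(1-j)+n|aj|+0.4(D-i)\big].$$
By (14), this is at most
$$(D-\tfrac32)(1+M)+0.494+0.823M+0.473g+0.152(\tfrac23-i),$$
which is smaller than the right side of (13).

*Proof of (W2).* We use four bounds.

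- $Q_i/h\le1-M+[(n+\frac12)i-b]/h\le1.48-M$.
- $|Q_j|/h\le\chi/2$.
- $M|2i'-a|\le h$. This is immediate for $a>0$. For $a\le0$, use $H-Ma=i+M(1-b)\le h$, which follows from $i\le1-M/2$ and $b\le\frac12$.
- $M|Q_M|/h\le0.36+0.48M$. Indeed, $MQ_M/h$ lies between $-\frac i2+Ai(\frac12-n)\ge-0.36$ and $\frac16+\frac23M$.

Convexity in $1/y\in[\frac12,1]$ gives $\chi/2+0.172(1/y+M)\le0.253+0.172M$. Applying $z\ge\sqrt{1+z}\,\ln(1+z)$ to $z=k$ and $z=M$ gives
$$k+M\ge\Xi(3-\tau)(1+0.41M).$$
So (W2) follows from
$$(1+0.41M)(3-\tau)(0.13+0.27\tau^2)>(1.48-M)I+0.253+0.172M+0.38\tau(0.36+0.48M).$$
This is affine in $M\in[0,1]$. At $M=0$ and $M=1$, the difference of the two sides is at least, respectively,
$$0.092-0.46\tau+0.81\tau^2-0.404\tau^3,\qquad0.11-0.565\tau+1.14\tau^2-0.424\tau^3 .$$
Both cubics exceed $0.01$ on $[0,1]$. Their minima are near $\tau=0.41$ and $\tau=0.30$.

### Case 2: $2<k_0<14$

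Here $\beta\le\frac14$, $\sigma=q\beta/2\le0.163$, $y\le4$ and $n\ge1/(1+\sqrt{\omega_0})>0.2$. Therefore
$$T=n+(1-n)(1-j)-\sigma\omega\ge-\sigma k\ge-0.145h(k+M).$$
So $M'\le0.145M$ and $M\le M_0\exp(0.145\Xi)$.

From $q\ge1$, $M,\mu\ge0.82q$ and Lemma 4(b),
$$-0.1\le\Gamma\le\frac{M\mu-1}{(1+\mu)^2}\le\frac{M^2}{4(1+M)},\qquad-0.1\le a\le\frac M4 .$$
If $k_0\ge4$, then $M\mu>q$, so $\Gamma\ge0$ and $a\ge0$.

We split the range at $k_0=4$. Below, $\langle s_1,s_2\rangle$ means $s_1$ in the first subrange and $s_2$ in the second.

| Quantity | $2<k_0\le4$ | $4<k_0<14$ |
|---|---|---|
| upper bounds for $\Xi,\ \chi,\ \lvert\varrho\rvert$ | $0.805,\ 0.421,\ 0.05$ | $1.355,\ 0.6,\ 0.2$ |
| range of $M$ and $\mu$ | $[0.82,1.84]$ | $[1.39,4.26]$ |
| range of $n$ | $[0.3,0.55]$ | $[0.2,0.46]$ |
| upper bound for $\alpha\lvert A\rvert$ | $0.153$ | $0.128$ |
| upper bound for $-\vartheta$ | $0.39$ | $1.13$ |
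| range of $G/(1+M)$ | $[-0.041,0.064]$ | $[-0.186,0.091]$ |
| lower bounds for $j,\ e$ | $0.4,\ 0.225$ | $0.48,\ 0.34$ |
| upper bounds for $T,\ T/(1+M)$ | $0.6,\ 0.33$ | $0.401,\ 0.17$ |

The rows follow in order. We use Lemma 4(b) with $\bar s=0.145\max M$, then $G=\Gamma\vartheta$, then $e\ge q\mu/(2q+2\mu)$. For $j$ in the second column we use $j\ge z-1.13z^2/4$, where $z=M/(1+M)$. Consequently
$$|T|\le\langle0.33,0.17\rangle\omega,\qquad-\langle0.184,0.095\rangle\le\frac{M'}{1+M}\le0.118 .$$

The bracket in (8) is at least $0.95M$. It is at most $1.01M$ if $M\le1$, and at most $(1+M)^2/4$ if $M\ge1$. Also $\omega/(k+M)^2\le(1+M)/4M^2$. Hence
$$H\ge0.77,\qquad H/(k+M)\le\langle0.57,0.51\rangle .$$
Moreover $AT\le M/6$, $\chi/(k+M)\le1/(8M)$ and $(k-M)|AT|\le0.66M\omega$. These give $0\le i'\le\langle0.6,0.54\rangle$.

*Bound on $j'$.* Let $v=\langle0.26,0.18\rangle$. Note that $-(1-n)A\le\langle0.05,0\rangle(1+M)$. At $\xi_s$, and wherever $|j'|=v$, the bounds above give
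$$\mathcal A/h\ge\langle1.54,1.75\rangle(1+M)+\langle0.855,0.9\rangle(k-M),$$
$$|\mathcal S|/h\le\langle0.38,0.293\rangle(1+M)+\langle0.219,0.16\rangle(k-M).$$
Thus $\mathcal Av>|\mathcal S|$, and $|j'|<v$.

*Weights.* Put $\tau=\xi/\Xi$ and take
$$W=1,\qquad I=\langle0.05+0.31\tau+0.1\tau^2,\ \ 0.2+0.47\tau+0.27\tau^2\rangle,\qquad K=\langle0.81,1.112\rangle\xi .$$
Then $I\le\langle0.46,0.94\rangle$. Inequality (W3) follows from $0\le x\le\langle0.967,2\rangle$.

*Proof of (W1).* Since $I\le1$, we have $G+T+|T-G|I\le(1+I)(G_++T_+)$. Also $\omega/(1+M)\le\exp((1-\tau)\Xi)$ and $\xi/(1+M)\le0.368\tau$. Recall that $D-i=h+a$. After division by $h(1+M)$, it suffices that
$$\begin{aligned}&\frac{1+I}{1.8}\langle0.394,0.261\rangle+\langle0.05,0\rangle+\frac{vI}{0.9}\langle0.648,0.81\rangle+0.12\Big(\frac23+\frac{2v}{0.9}\Big)\exp((1-\tau)\Xi)\\
&\qquad+0.368\tau\,\langle0.81,1.112\rangle\Big(\langle0.753,0.648\rangle+\frac53v\Big)<1 .\end{aligned}$$
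The left side is convex in $\tau$. It is below $0.71$ at $\tau=0$ and below $0.96$ at $\tau=1$.

*Proof of (W2).* If $T>0$, then $0\le T(1+(1-\chi)A)\le1\le2H$. In that case $T$ may be dropped from the upper bounds for both $Q_i$ and $|Q_j|$.

By (6),
$$\frac{M(1-i)}{k+M}=\frac{M(k+B(M-q))}{(k+M)^2}\le\frac14+\frac{(M^2-1)_+}{16M}.$$
Together with $-1\le i\le0.7$, this gives $M|Q_M|\le\langle0.41,0.57\rangle h(k+M)$. We also have $\xi/M\le\langle0.731,0.627\rangle\tau$ and $\omega/(k+M)\le\langle1.11,1\rangle$.

So the right side of (W2), divided by $h(k+M)$, is at most
$$\langle0.216,0\rangle I+\frac{\langle0.57,0.51\rangle}{1.8}(\chi-I)_++\frac{0.145\chi}2\Big(I+\frac53\Big)+\langle0.193,0.144\rangle+\langle0.243,0.398\rangle\tau .$$
By convexity in $I$, the first four terms total at most $\langle0.375,0.34\rangle$. On the other hand,
$$I'\ge\langle0.385+0.248\tau,\ \ 0.346+0.398\tau\rangle .$$
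This proves (W2).

### Case 3: $k_0\ge14$

Put $\epsilon=1/(M_0+3)\le0.154$, $L=\ln M_0$ and $\tau=\xi/L\le1$. Then $\sigma\le\epsilon$, $\eta\le\epsilon$ and $\epsilon L\le0.202$.

We have $a\ge0$, $0\le j\le1$ and $-1\le i\le0.6$. By (11) and the formula for $T$ that follows it, both $T$ and $G$ lie in $[-e,0]$. Hence
$$|R_i|\le\epsilon\omega/2,\qquad R_j\ge(1+M)h+|R_i|,\qquad0\le M'\le M\epsilon/h .$$
Again by (11),
$$1-j\le0.371+\frac{2\Delta}{3(1+M)},\qquad\frac{\xi+\Delta}{1+M}\le\frac{\ln M}{1+M}\le0.279. \tag{15}$$

Since $\beta\le1/(M+2)$, the bracket in (8) lies in $[M,2M-2]$. Also $k\sigma\le qy/2\le M$. Therefore
$$0\le i'\le\frac{2(M-1)\omega}{(k+M)^2}\le\frac12 .$$

*Bound on $j'$.* Using $\frac14+a\le\frac56h$ and (15),
$$|\mathcal S|\le\epsilon\omega(\tfrac14+a)+\epsilon\big(M(1-j)+nA\big)\le\epsilon h(\tfrac56\omega+1+M).$$
At $\xi_s$, and wherever $|j'|=\epsilon$, we have $\mathcal A\ge h(1+M+\omega)-\epsilon\omega/2$. Since $\epsilon/2<h/6$, we get $|j'|<\epsilon$.

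*Weights.* Take
$$W=1-\tau/4,\qquad I=1+\tau/2,\qquad K=1.4\xi .$$
We have $|\varrho|<1$, and (W3) follows from $0.69\le x\le\frac53$.

*Proof of (W1).* We have $I-W\le\frac34$ and $(\frac38+a+2\epsilon)/h\le1.204$. So it suffices that
$$\tfrac34(1+M)+\frac{k-M}{4L}>1.204\,\epsilon\omega+\tfrac53\epsilon M+1.4\xi(1-j+0.305).$$
Write $\omega=(1+M)+(k-M)$. The terms in $k-M$ are controlled because $1.204\cdot0.202<\frac14$. By (15), the other terms on the right, divided by $1+M$, total at most
$$0.186+0.257+1.4\big(0.676\cdot0.279+0.279^2/6\big)<0.73 .$$

*Proof of (W2).* Here $|Q_j|\le\frac12(H+|T|)+a$, $W\le I$ and $|2i'-a|\le1$. Therefore
$$Q_iI+|Q_j|W+|2i'-a|\omega\eta\le-(M-1)hI+\tfrac{17}8\epsilon\omega .$$
Now $\frac{17}8\epsilon\omega\le0.43\,\omega/L<(k+M)hI'$. Finally $|Q_M|\le2.05h$, and since $M\ge3.5$,
$$2.05K\le2.87\tau\ln M\le1.5\tau(M-1)\le(M-1)I .$$
This completes the proof of Proposition 5. ∎

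## 5. Proof of Theorem 2

We use the classical local theory of one-dimensional free boundary problems [8]. Compatible $C^1$ data with a strong Lax shock have a unique local piecewise $C^1$ solution, with $s\in C^2$. The solution continues as long as $s$ stays away from zero, the shock stays uniformly close to the strong-shock limit, and $\mathbf w$ and $r\partial_r\mathbf w$ stay bounded.

### Step 1. Setup

For small $\delta_1>0$, replace $I$ by $I+\delta_1$ and $K$ by $K+\delta_1(1+2\xi)$. Put $\Sigma=\eta+\delta_1(1+\xi)$. Then (W1)–(W3) hold strictly, with $\Sigma$ in place of $\eta$.

For sufficiently small $\delta>0$ they persist on $[-\delta,\xi_s+\delta]$, with all four weights positive. At $\xi_s+\delta$ the profile has $k<M$.

Let $r_2(t)$ be the first radius beyond $s(t)$ at which $\xi=\xi_s+\delta$. Let $\Omega=\{s(t)\le r\le r_2(t)\}$. Fix a small $0<\nu\le\min(1,2\lambda-2)$, and set
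$$Z(t)=\max_{s(t)\le r\le r_2(t)}r^{-\nu}\max\Big\{\frac{|\tilde j|}W,\frac{|\tilde i|}I,\frac{|\tilde M|}K,\frac{|\tilde\sigma|}\Sigma\Big\}.$$
The hypotheses give $Z(-1)=O(\varepsilon)$ and $\lambda|\dot s(-1)|=1+O(\varepsilon)$.

We bootstrap the bounds
$$Z\le C_1\varepsilon,\qquad\big|\ln(\lambda s^{\lambda-1}|\dot s|)\big|\le0.1. \tag{16}$$
Here $C_1$ is chosen large, and then $\varepsilon$ small. Until $C_1$ is fixed, constants in $O(\cdot)$ do not depend on it.

Under (16), $t$ stays below $1/2$, so the interior flow is defined. Also $N\xi>0$ in $\Omega$, so $r_2$ is $C^1$ and $r_2/s$ is bounded. By (4), all three characteristic families leave $\Omega$ through $r_2$. Thus the solution in $\Omega$ is determined independently of the flow outside it.

### Step 2. The shock

By the Rankine–Hugoniot conditions, the exterior traces of $\ln\rho$, $U-\ln|\dot s|$ and $\gamma P-2\ln|\dot s|$ are smooth functions of
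$$\mathbf z=(\rho^a,\ u^a/\dot s,\ p^a/\dot s^2).$$
The last two entries are $O(\varepsilon s^\nu)$. The mean density inside the shock is $\rho^a(t,s)+O(\varepsilon s)$. Hence $\xi$ and $M-M_0$ are $O(\varepsilon s^\nu)$ on the shock.

The tangential derivative
$$Y_s=\frac s{m\dot s}\frac{\mathrm d}{\mathrm dt}=N-\frac u{\dot s}(X+N)$$
equals $(N-k_0X)/\omega_0$, up to coefficients of size $O(\varepsilon s^\nu)$.

Put $\beta_s=-Y_s\ln|\dot s|$. Then $Y_s\mathbf z=O(\varepsilon s^\nu)(1+|\beta_s|)$. Since $Y_sU$ is bounded, so is $\beta_s$. It follows that, up to $O(\varepsilon s^\nu)$,
$$Y_sU=-\beta_s,\qquad Y_sP=Y_sS=-q\beta_s .$$
So (5) and (6) hold at the shock to that accuracy, with $\beta_s$ in place of $\beta$. Subtracting the profile relations gives, up to $O(\varepsilon s^\nu)$,
$$\tilde i=\varrho\tilde j,\qquad\tilde\sigma=\eta\tilde j=\tfrac q2(\beta_s-\beta),\qquad\tilde M=0. \tag{17}$$
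In particular,
$$\frac{\mathrm d\ln(s^{\lambda-1}|\dot s|)}{\mathrm d\ln s}=m(\beta-\beta_s)=O(C_1\varepsilon s^\nu). \tag{18}$$
Integration improves the second bound in (16).

### Step 3. The inner region

Suppose that $Z$ reaches $C_1\varepsilon$ for the first time, at some point and in one of its four components.

If that component is $\tilde i$, $\tilde M$ or $\tilde\sigma$, the point is not on the shock. This follows from (17) for large $C_1$, because $I(0)>|\varrho|$, $K(0)>0$ and $\Sigma(0)>\eta$. The characteristics that carry $\tilde j$ run into the shock. So in every case the relevant backward characteristic stays in $\Omega$ for a short time.

Differentiate the weighted modulus of that component along its future-directed field $-E_-$, $E_+$ or $X$, using (12). The linear terms contribute at most $-c_1C_1\varepsilon$, where $c_1>0$ depends only on the profile and the weights. For $\tilde j$ this is (W1), and for $\tilde i$ it is (W2). For $\tilde M$ it follows from the strict form of (W3) and $\bar b\ge-O(\delta)$. For $\tilde\sigma$ it follows from $\Sigma'>0$.

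The factor $r^{-\nu}$ and the nonlinear terms contribute $O(\nu+C_1\varepsilon)C_1\varepsilon$. For small $\nu$ and $\varepsilon$ the derivative is therefore negative. This contradicts the choice of the first time, and closes (16).

The quantities $NU$, $NP$ and $NS$ are now bounded in $\Omega$. So the solution in $\Omega$ continues until $s\to0$, at some time $t_*$. By (18),
$$\lambda s^{\lambda-1}|\dot s|=\kappa_*+O(\varepsilon s^\nu),\qquad\kappa_*=1+O(\varepsilon).$$
Integration gives $t_*=O(\varepsilon)$ and the first estimate in (2).

Put $\rho_*=\rho^a(t_*,0)$. At $r=s(t)$, the values of $(\xi,U,P,S)$ agree with those of the rescaled Guderley flow up to $O(\varepsilon s^\nu)$. At fixed $t$, both flows satisfy, to the same accuracy,
$$N(\xi,U,P,S)=\big(k\bar h,\ \bar b-1,\ \bar M\bar a,\ -2\bar e\big)(\xi).$$
The interval of $\ln r$ has bounded length. Gronwall's inequality gives the second estimate in (2) on $\Omega$.

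### Step 4. The outer region

For $r\ge r_2(t)$, write (1) as
$$r^\lambda\partial_t\mathbf w+\mathbf A(\mathbf w)\,r\partial_r\mathbf w=\mathbf f(\mathbf w).$$
The matrix $\mathbf A$ has distinct eigenvalues $\Lambda_l=r^{\lambda-1}(u+lc)$, for $l=-1,0,1$. Let $\mathbf l_l(\mathbf w)$ be smooth left eigenvectors, and put
$$\mathcal L_l=r^\lambda\partial_t+\Lambda_lr\partial_r,\qquad\psi_l=\mathbf l_l\cdot r\partial_r\mathbf w .$$
Then $\mathcal L_l\psi_l$ and $\mathcal L_0\mathbf w$ are smooth functions of $(\mathbf w,\psi)$.

The reference values $(\mathbf w_*,\psi_*)$ are smooth functions of $\zeta_*=\kappa_*(t_*-t)/r^\lambda\in[0,1]$. Let $\mathbf v=(\mathbf w-\mathbf w_*,\psi-\psi_*)$. While $\mathbf v$ is small, each of its components $v$ satisfies $|\mathcal L_lv|\le C_2|\mathbf v|$ for the corresponding $l$, where $|\cdot|$ is the maximum norm.

This region is uniformly beyond the sonic line, so
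$$\mathcal L_l\zeta_*=-\kappa_*(1+V+lC)+O(|\mathbf v|)\le-c_2<0 .$$
Take $\phi=(1+1/r)^\nu\exp(C_3\zeta_*)$, with $C_3$ so large that $\mathcal L_l\ln\phi\le-2C_2$. Then
$$\mathcal L_l|\phi v|\le-2C_2|\phi v|+C_2\sup|\phi\mathbf v| .$$

Every backward characteristic reaches $t=-1$ or $r=r_2(t)$. There $|\phi\mathbf v|=O(\varepsilon)$, by the hypothesis and Step 3. Hence, on each compact time interval of existence,
$$\sup|\phi\mathbf v|\le\max\big\{O(\varepsilon),\ \tfrac12\sup|\phi\mathbf v|\big\}.$$
So $|\phi\mathbf v|=O(\varepsilon)$. This preserves the smallness of $\mathbf v$, continues the whole solution up to $t_*$, and proves (2). ∎
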